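\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,booktabs}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\La}{\Lambda}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
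\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Coxeter's conjecture on perfect lattices]{Small configurations of minimal
vectors, Cayley's formula and Coxeter's conjecture on perfect lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11H55, 11H31, 52C17, 05B35, 05C30}
\keywords{Perfect forms, extreme lattices, Hermite invariant, Voronoi cells,
barycenter matrix, spanning trees}

\begin{abstract}
We show that $n(n+1)/2$ vectors of $\R^n$ which lie on no quadratic cone contain
at least $(n+1)^{n-1}$ bases of $\R^n$, and we determine the case of equality.
Applied to minimal vectors, this count proves Coxeter's conjecture in every
dimension: up to similarity, the root lattice $\A_n$ is the unique least dense
perfect lattice.
\end{abstract}

\maketitle

Let $\La$ be a Euclidean lattice of dimension $n\ge 1$ and let
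$\gamma(\La)=\min\La/(\det\La)^{1/n}$ be its Hermite invariant, which measures
the density of the associated sphere packing. The local maxima of $\gamma$ are
the \emph{extreme} lattices. They belong to the larger set of \emph{perfect}
lattices, which is finite up to similarity. The lattice packing problem asks for
the largest value of $\gamma$ on this set, and we are concerned here with the
smallest. A conjecture going back to Coxeter's 1951 memoir \cite{Cox} predicts
that it is taken at the root lattice $\A_n$. The question can be decided by
inspection whenever the perfect lattices have been listed. This was done for
$n\le5$ by Korkine and Zolotarev \cite{KZ}, for $n=6$ by Barnes \cite{Ba}, for
$n=7$ by Jaquet-Chiffelle \cite{Ja}, for $n=8$ by Dutour Sikiri\'c, Sch\"urmann
and Vallentin \cite{DSV}, and for $n=9$ by Dutour Sikiri\'c and van Woerden
\cite{DW}. As far as we know, the conjecture was open for every $n\ge10$.

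Theorem \ref{coxeter} below settles it for all $n$. We prove that a perfect
lattice satisfies
\[
\gamma(\La)\ \ge\ \gamma(\A_n)=\frac{2}{(n+1)^{1/n}}\,,
\]
with equality only if it is similar to $\A_n$. Thus $\A_n$ is the unique worst
local optimum of the lattice packing problem. The proof uses neither a
classification nor a computer.

Our argument shares some objects with the approach of Dutour Sikiri\'c, Elbaz-Vincent, Kupers
and Martinet \cite{DEKM} to the cohomology of $\mathit{GL}_n(\Z)$. In dimensions
where the whole Voronoi complex is out of reach, they work with its smallest
well-rounded cells. These are configurations of $n$ independent minimal vectors,
which they classify by means of the sublattice that the vectors generate and of
its index. We use configurations of the same kind, but we count those which occur
in a given perfect lattice instead of classifying them. The sum of the squares of
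their indices is the determinant of the \emph{barycenter matrix}, an invariant
which serves in \cite{DEKM} to tell cells apart. A lower bound for this
determinant gives an upper bound for $\det\La$ (cf.~\S\ref{ssec:bary}).

For $\A_n$ the configurations in question are the spanning trees of the complete
graph on $n+1$ vertices, and there are $(n+1)^{n-1}$ of them by Cayley's formula
\cite{Cay}. Our main step is to show that no family of vectors of full perfection
rank contains fewer (Theorems \ref{count} and \ref{equality}). For this we adapt
a classical inductive proof of Cayley's formula, in which rooted forests are
sorted according to the neighbours of a root (see \cite{AZ,Ta}). The role of the
graph is taken over by a decomposition of the quotients of the family
(Lemma \ref{quotient}).

The closest earlier results valid in all dimensions that we know of go back to
Korkine and Zolotarev (see \cite{KZ} and Chapters 3 and 6 of \cite{Ma}). A perfect
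lattice has at least $n$ pairs of minimal vectors outside any hyperplane, and it
is similar to $\A_n$ if all the indices above are equal to $1$. General lower
bounds for $\gamma$ are discussed in Remark \ref{hadamard}.

\smallskip
{\bfseries Organization of the paper:}
In \S\ref{sec1} we fix the notation and state the conjecture. In \S\ref{sec2} we
relate the determinant of a lattice to its configurations of $n$ independent
vectors. These configurations are counted in \S\ref{sec3}, and the conjecture is
deduced in \S\ref{sec4}. Consequences for the Voronoi cells are drawn in
\S\ref{sec5}. In \S\ref{sec6} we treat perfect Hermitian forms over imaginary
quadratic fields.

\tableofcontents

\section{The Voronoi theory of perfect lattices}\label{sec1}

The material of this section is classical, see \cite{Vo,Ma}.

\subsection{Perfect lattices}\label{ssec:perfect}

Let $E$ be a Euclidean space of dimension $n\ge1$, with norm $N(v)=v\cdot v$, and
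let $\La\subset E$ be a lattice of rank $n$. We write $\min\La$ for the least norm
of a non-zero vector of $\La$, and $\det\La$ for the determinant of the Gram
matrix of a $\Z$-basis. Let $S(\La)$ be a set of representatives of the pairs
$\pm v$ of vectors of $\La$ of norm $\min\La$. The lattice is \emph{perfect} if
no non-zero quadratic form on $E$ vanishes on $S(\La)$. Equivalently, its
\emph{perfection rank}, which is the dimension of the span of the tensors
$v\otimes v$ with $v\in S(\La)$, is equal to $\binom{n+1}2$. Every extreme lattice
is perfect \cite{KZ,Vo}.

The \emph{Voronoi cell} of a perfect lattice is the convex hull of these tensors.
A face of this polytope is \emph{well-rounded} if the vectors $v$ which give its
vertices span $E$. Such a face has dimension at least $n-1$.

\begin{example}\label{An}
Let $I$ be the identity matrix of size $n$ and $J$ the matrix with all entries
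equal to $1$. The lattice $\A_n$ has a basis $(e_1,\dots,e_n)$ with Gram matrix
$I+J$, so that
\[
N\Big(\sum_i x_ie_i\Big)=\sum_i x_i^2+\Big(\sum_i x_i\Big)^2 .
\]
Its determinant is $n+1$, its minimum is $2$, and its minimal vectors are the
$\pm e_i$ and the $\pm(e_i-e_j)$ for $i<j$. A quadratic form which vanishes on
these vectors is zero, so $\A_n$ is perfect. It is also extreme (see Chapter 4 of
\cite{Ma}).
\end{example}

\subsection{The least dense perfect lattice}

Coxeter's conjecture can be formulated for extreme lattices or for perfect
lattices. We consider the second and stronger form.

\begin{conj}[Coxeter]\label{conj}
Every perfect lattice $\La$ of dimension $n$ satisfies
$\gamma(\La)\ge\gamma(\A_n)$.
\end{conj}

Table \ref{table} shows the size of the lists involved in a direct verification.

\begin{table}[h]
{\small
\begin{tabular}{ccccccccc}
\toprule
$n$ & 2 & 3 & 4 & 5 & 6 & 7 & 8 & 9\\
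\midrule
\# classes & 1 & 1 & 2 & 3 & 7 & 33 & 10916 & 2237251040\\
$\gamma(\A_n)$ & 1.155 & 1.260 & 1.337 & 1.398 & 1.446 & 1.486 & 1.520 & 1.549\\
\bottomrule
\end{tabular}}
\medskip
\caption{Similarity classes of perfect lattices (after \cite{DW}) and the rounded
Hermite invariant of $\A_n$.}\label{table}
\end{table}

\begin{rem}\label{hadamard}
Hadamard's inequality, applied to $n$ independent minimal vectors, gives
$\gamma(\La)\ge1$ for a perfect lattice. One can also apply it to $\binom{n+1}2$
independent tensors $v\otimes v$, in the spirit of van Woerden \cite{vW}. These
have length $\min\La$ and lie in a lattice of covolume
$2^{n(n-1)/4}(\det\La)^{(n+1)/2}$, whence $\gamma(\La)\ge2^{(n-1)/(2n+2)}$. This
bound tends to $\sqrt2$ while $\gamma(\A_n)$ tends to $2$, so in terms of density
it falls short of the conjecture by an exponential factor.
\end{rem}

\section{Small configurations of vectors}\label{sec2}

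\subsection{Perfect frames}

Let $V$ be a real vector space of dimension $n\ge0$, and let $\cQ(V)$ be the space
of quadratic forms on $V$.

\begin{nota}
A \emph{family} $X$ in $V$ is a finite indexed family of vectors, in which
repetitions and the zero vector are allowed. Subfamilies, disjointness and
partitions refer to the index set. A \emph{basis in $X$} is a subfamily which is a
basis of the vector space $V$, and $b(X)$ is the number of bases in $X$. In
particular $b(X)=1$ if $n=0$. We write $\lan X\ran$ for the linear span. If
$F\subset V$ is a subspace, $X/F$ is the family of the images in $V/F$, with the
same index set.
\end{nota}

If $C\subset X$ is linearly independent, the bases in $X$ which contain $C$
correspond bijectively to the bases in $X/\lan C\ran$. This has two consequences.
First, if $X$ has no zero member, then counting the bases with a marked member
gives
\begin{equation}\label{eq:marked}
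n\,b(X)=\sum_{v\in X}b\big(X/\lan v\ran\big).
\end{equation}
Second, if $B$ is a basis of $V$ and $Y$ is any family, then sorting the bases in
$Y\sqcup B$ by their intersection with $B$ gives
\begin{equation}\label{eq:sort}
b(Y\sqcup B)=\sum_{C\subset B}b\big(Y/\lan C\ran\big).
\end{equation}

\begin{defi}
A family $P$ in $V$ is a \emph{perfect frame} if the evaluation map
$\cQ(V)\to\R^P$ is bijective.
\end{defi}

A perfect frame has $\binom{n+1}2$ members. By surjectivity they are non-zero and
pairwise non-proportional. They span $V$, since otherwise the square of a non-zero
linear form would vanish on $P$. Any set of vectors on which no non-zero quadratic
form vanishes contains a perfect frame. This applies to $S(\La)$ when $\La$ is
perfect.

\begin{example}\label{standard}
Let $(e_1,\dots,e_n)$ be a basis of $V$ and put $e_0=0$. For $0\le i<j\le n$ choose
a non-zero multiple of $e_i-e_j$. These vectors form a perfect frame, and we call
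such a frame \emph{standard}. Its members correspond to the edges of the complete
graph on $\{0,\dots,n\}$. A subfamily is independent if and only if it contains no
cycle, so the bases in a standard frame are the $(n+1)^{n-1}$ spanning trees.
\end{example}

\subsection{Indices and the barycenter matrix}\label{ssec:bary}

Fix a $\Z$-basis of a lattice $\La\subset E$ and let $A$ be its Gram matrix. Let
$X$ be a family of vectors of $\La$ which spans $E$, and let $T$ be the integral
matrix whose columns are the coordinates of the members of $X$. We put
\[
M(X)=T\,T^t .
\]
For $X=S(\La)$ this is the barycenter matrix of $\La$ (see \S9.7 of \cite{Ma} and
\S2.1 of \cite{DEKM}). If $B$ is a basis in $X$, we denote by $\La_B$ the
sublattice that it generates.

\begin{lem}\label{bary}
With the above notation, the following hold.
\begin{enumerate}
\item We have $\det M(X)=\sum_B[\La:\La_B]^2$, where $B$ runs over the bases in
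$X$.
\item We have
\[
\det\La\cdot\det M(X)\le\Big(\frac1n\sum_{v\in X}N(v)\Big)^n,
\]
with equality if and only if $A\,M(X)$ is a scalar matrix.
\end{enumerate}
\end{lem}

\begin{proof}
By the Cauchy--Binet formula, $\det M(X)$ is the sum of the squares of the
$n\times n$ minors of $T$. Such a minor is $\pm[\La:\La_B]$ if its columns form a
basis $B$, and it is zero otherwise. This proves (1).

The matrix $A\,M(X)$ is conjugate to the positive definite symmetric matrix
$A^{1/2}M(X)A^{1/2}$, and its trace is $\Tr(T^tAT)=\sum_{v\in X}N(v)$. Hence (2) is
the inequality between the geometric and arithmetic means of its eigenvalues.
\end{proof}

For a standard frame in $\A_n$, part (1) is Kirchhoff's matrix-tree theorem for
the complete graph.

\section{Enumeration of the bases in a perfect frame}\label{sec3}

In this section $V$ is a real vector space of dimension $n$. No lattice and no
Euclidean structure are involved.

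\subsection{Quotients of a perfect frame}

We start with a standard consequence of the Laplace expansion, which is the linear
case of the multiple exchange property for bases (cf.~\cite{Gr}).

\begin{lem}\label{laplace}
Let $\KK=\R$ or $\CC$, and let $U=U_1\oplus\dots\oplus U_t$ be a
finite-dimensional $\KK$-vector space of $\KK$-valued functions on $V$. Let $P$ be
a family such that the evaluation map $U\to\KK^P$ is bijective. Then there is a
partition $P=P_1\sqcup\dots\sqcup P_t$ such that each evaluation map
$U_i\to\KK^{P_i}$ is bijective.
\end{lem}

\begin{proof}
Choose a basis of each $U_i$, and consider the invertible matrix whose rows list
the values of these functions on $P$. Expand its determinant along the $t$ blocks
of rows. We obtain a sum over the partitions $P=P_1\sqcup\dots\sqcup P_t$ with
$|P_i|=\dim U_i$. Each term is, up to sign, the product of the determinants of the
maps $U_i\to\KK^{P_i}$, and at least one term is non-zero.
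\end{proof}

\begin{lem}\label{quotient}
Let $P$ be a perfect frame in $V$ and let $F\subset V$ be any subspace, of
dimension $k$. There is a partition
\[
P=P_0\sqcup B_1\sqcup\dots\sqcup B_k\sqcup R,\qquad |R|=\tbinom{k+1}2,
\]
such that $P_0/F$ is a perfect frame in $V/F$ and each $B_i/F$ is a basis of
$V/F$.
\end{lem}

\begin{proof}
Let $W\subset V^*$ be the space of linear forms which vanish on $F$, identified
with $(V/F)^*$. Extend a basis $w_1,\dots,w_{n-k}$ of $W$ by $y_1,\dots,y_k$ to a
basis of $V^*$. Sorting the monomials of degree two gives
\[
\cQ(V)=\cQ(V/F)\oplus y_1W\oplus\dots\oplus y_kW\oplus
\lan y_iy_j : i\le j\ran .
\]
Let $P_0,B_1,\dots,B_k,R$ be the corresponding parts provided by
Lemma \ref{laplace}. Then $P_0/F$ is a perfect frame by definition, and $R$ has the
stated size. Each $B_i$ has $n-k$ members, and the determinant of
$y_iW\to\R^{B_i}$ is
\[
\prod_{v\in B_i}y_i(v)\cdot\det\big(w_j(v)\big)_{1\le j\le n-k,\ v\in B_i}\,.
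\]
The last factor is therefore non-zero, which means that $B_i/F$ is a basis of
$V/F$.
\end{proof}

The additional bases have to be carried through the induction, and this leads to
the next definition.

\begin{defi}\label{level}
Let $x\ge0$ be an integer. A family in $V$ has \emph{level} $x$ if it contains
pairwise disjoint subfamilies $P,B_1,\dots,B_x$, where $P$ is a perfect frame and
each $B_i$ is a basis of $V$. We do not require $x$ to be maximal.
\end{defi}

\begin{cor}\label{levelup}
If $X$ has level $x$ and $\dim F=k$, then $X/F$ has level $x+k$.
\end{cor}

\begin{proof}
By Lemma \ref{quotient}, the image of $P$ contains a perfect frame and $k$ bases,
all disjoint. The image of each of the $x$ given bases spans $V/F$, so it contains
one more basis.
\end{proof}

\subsection{The lower bound}

For integers $n,x\ge0$ we put
\[
c(n,x)=(x+1)(n+x+1)^{n-1}.
\]
Note that $c(0,x)=1$. For $x\ge1$ we have
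\begin{equation}\label{eq:abel}
\sum_{k=0}^n\binom nk\,c(n-k,\,x-1+k)=c(n,x).
\end{equation}
Indeed, with $t=n+x$ the left-hand side is
\[
\sum_{k=0}^n\binom nk(x+k)\,t^{n-k-1}
=\frac{x(t+1)^n+n(t+1)^{n-1}}t=(x+1)(t+1)^{n-1},
\]
where the last equality holds because $x(t+1)+n=(x+1)t$.

\begin{thm}\label{count}
A family $X$ of level $x$ in a space of dimension $n$ satisfies $b(X)\ge c(n,x)$.
In particular, a perfect frame contains at least $(n+1)^{n-1}$ bases.
\end{thm}

\begin{proof}
We use induction on $n$ and, for fixed $n$, on $x$. For $n=0$ both sides are equal
to $1$. Let $n\ge1$. Removing members does not increase $b$, so we may assume that
$X=P\sqcup B_1\sqcup\dots\sqcup B_x$ as in Definition \ref{level}.

Suppose first that $x=0$. For $v\in P$, the family $P/\lan v\ran$ has level $1$ in
dimension $n-1$ by Corollary \ref{levelup}. By \eqref{eq:marked} and the induction
hypothesis,
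\begin{equation}\label{eq:start}
n\,b(P)=\sum_{v\in P}b\big(P/\lan v\ran\big)\ge\binom{n+1}2\,c(n-1,1).
\end{equation}
Since $c(n-1,1)=2(n+1)^{n-2}$, the right-hand side is $n(n+1)^{n-1}=n\,c(n,0)$.

Suppose now that $x\ge1$, and put $Y=P\sqcup B_1\sqcup\dots\sqcup B_{x-1}$. If
$C\subset B_x$ has $k$ members, then $Y/\lan C\ran$ has level $x-1+k$ in dimension
$n-k$ by Corollary \ref{levelup}. The induction hypothesis applies to this family,
because the dimension has dropped if $k\ge1$ and the level has dropped if $k=0$.
By \eqref{eq:sort} and \eqref{eq:abel},
\begin{equation}\label{eq:step}
b(X)=\sum_{C\subset B_x}b\big(Y/\lan C\ran\big)
\ge\sum_{k=0}^n\binom nk\,c(n-k,\,x-1+k)=c(n,x).
\end{equation}
This completes the induction.
\end{proof}

\begin{rem}
The bound is attained for all $n$ and $x$. Take a standard frame together with $x$
further copies of $(e_1,\dots,e_n)$. Its bases correspond to the forests on $n+x+1$
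labelled vertices with $x+1$ prescribed roots. There are $c(n,x)$ such forests, and
\eqref{eq:abel} is the recursion by which they are counted in \cite{AZ,Ta}.
\end{rem}

\begin{cor}\label{relative}
Let $P$ be a perfect frame in $V$ and let $F$ be a subspace of dimension $k$. Then
\[
b(P/F)\ge c(n-k,k)=(k+1)(n+1)^{n-k-1}.
\]
If equality holds, then $F$ contains at least $\binom{k+1}2$ members of $P$.
\end{cor}

\begin{proof}
Take the partition of Lemma \ref{quotient}. The family $(P\smallsetminus R)/F$ has
level $k$, so it already contains at least $c(n-k,k)$ bases. If some member of $R$
were outside $F$, its image would belong to a basis in the spanning family $P/F$,
and the inequality would be strict.
\end{proof}

\subsection{The case of equality}

\begin{thm}\label{equality}
A perfect frame $P$ in dimension $n\ge1$ satisfies $b(P)=(n+1)^{n-1}$ if and only
if it is standard.
\end{thm}

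\begin{proof}
Standard frames give equality by Example \ref{standard}. We prove the converse by
induction on $n$. For $n=1$ there is nothing to show. For $n=2$, any three pairwise
non-proportional vectors are multiples of $e_1,e_2,e_1-e_2$ for a suitable basis.
Let $n\ge3$ and assume that $b(P)=(n+1)^{n-1}$.

\smallskip
\emph{Step 1: the quotient by a member.}
Let $e$ be any member of $P$, and denote images in $V/\lan e\ran$ by a bar.
Lemma \ref{quotient} gives $P=P_0\sqcup B\sqcup R$ with $|R|=1$. The members of
$\bar P_0$ and $\bar B$ are non-zero, so $R=\{e\}$. Equality holds in
\eqref{eq:start}, hence $b(\bar P_0\sqcup\bar B)=c(n-1,1)$. Then equality holds
term by term in \eqref{eq:step} for this family, that is,
\[
b\big(\bar P_0/\lan C\ran\big)=c(n-1-k,\,k)
\qquad\text{for all } C\subset\bar B \text{ with } |C|=k .
\]
For $k=0$, the induction hypothesis shows that $\bar P_0$ is standard. We identify
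its members with the edges of a complete graph on $n$ vertices. A plane spanned by
two edges contains exactly three edges, forming a triangle, if the two are
adjacent, and contains no other edge if they are disjoint.

We now apply Corollary \ref{relative} to $\bar P_0$. For $k=1$ it shows that every
member of $\bar B$ is proportional to an edge. For $k=2$ it shows that any two of
these edges are adjacent. Pairwise adjacent edges have a common vertex unless they
form a triangle, and a triangle is excluded because $\bar B$ is independent. As
$|\bar B|=n-1$, we have proved the following for every $e\in P$.
\begin{itemize}
\item[$(*)$] Up to non-zero scalars, the images of the members of
$P\smallsetminus\{e\}$ in $V/\lan e\ran$ are the edges of a standard frame. The
edges through one vertex occur twice, and the other edges occur once.
\end{itemize}

\smallskip
\emph{Step 2: subspaces of dimension three.}
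By a \emph{triple} we mean three members of $P$ which lie in a plane. By $(*)$, a
plane contains at most three members, so two distinct triples have at most one
member in common. The triples containing $e$ correspond to the double edges in
$(*)$.

Suppose that a subspace $L$ of dimension three contains six members of $P$, and let
$v$ be one of them. The plane $L/\lan v\ran$ contains the images of the other five.
By $(*)$ for $v$, these images form a triangle with multiplicities $2,2,1$, since
every other plane contains at most three images. Hence $v$ belongs to two triples
contained in $L$.

\smallskip
\emph{Step 3: reconstruction of $P$.}
Fix $e\in P$. Number the vertices in $(*)$ from $1$ to $n$, so that the double
edges are the $\{1,j\}$. For $2\le j\le n$, let $u_j,u_j'$ be the two members of
$P$ above $\{1,j\}$. The vectors $e,u_j,u_j'$ are coplanar and pairwise
non-proportional. We can therefore write $e=a_j+a_j'$, where $a_j$ and $a_j'$ are
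non-zero multiples of $u_j$ and $u_j'$. The vectors $e,a_2,\dots,a_n$ form a basis
of $V$.

For $2\le i<j\le n$, let $v_{ij}$ be the member above $\{i,j\}$. The subspace
$\lan e,a_i,a_j\ran$ contains exactly six members, namely
$e,u_i,u_i',u_j,u_j',v_{ij}$. By Step 2 it contains two triples through $v_{ij}$.
The plane of such a triple does not contain $e$, because $\{i,j\}$ is not a double
edge. So each of the two triples consists of $v_{ij}$, one of $u_i,u_i'$ and one of
$u_j,u_j'$. They have only $v_{ij}$ in common, hence $v_{ij}$ spans one of the two
lines
\begin{align*}
\lan a_i,a_j\ran\cap\lan e-a_i,\,e-a_j\ran&=\lan a_i-a_j\ran,\\
\lan a_i,\,e-a_j\ran\cap\lan e-a_i,\,a_j\ran&=\lan a_i+a_j-e\ran .
\end{align*}
Exchanging $u_j$ and $u_j'$ replaces $a_j$ by $e-a_j$ and exchanges these two
lines. By doing so for suitable $j\ge3$, we may assume that $v_{2j}$ is
proportional to $a_2-a_j$ for all $j\ge3$.

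Let $3\le i<j\le n$. The images of $v_{2i},v_{2j},v_{ij}$ form a triangle, so they
are dependent. On the other hand $\bar a_2-\bar a_i$, $\bar a_2-\bar a_j$ and
$\bar a_i+\bar a_j$ are independent. This rules out the second line, and $v_{ij}$
is proportional to $a_i-a_j$. Up to scalars, $P$ thus consists of $e$, the $a_j$,
the $e-a_j$ and the $a_i-a_j$. It is standard for the basis $(e,a_2,\dots,a_n)$.
\end{proof}

\section{Density of perfect lattices}\label{sec4}

We return to a lattice $\La$ in a Euclidean space $E$ of dimension $n\ge1$.

\subsection{The barycenter matrix of a perfect frame}

\begin{prop}\label{detM}
Let $P$ be a perfect frame in $E$ whose members lie in $\La$. Then
\[
\det M(P)\ge(n+1)^{n-1}.
\]
Equality holds if and only if $\La$ has a $\Z$-basis $(e_1,\dots,e_n)$ such that
$P$ consists, up to signs, of the $e_i$ and the $e_i-e_j$ with $i<j$. In this basis
$M(P)=(n+1)I-J$.
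\end{prop}

\begin{proof}
Lemma \ref{bary}(1) and Theorem \ref{count} give
$\det M(P)\ge b(P)\ge(n+1)^{n-1}$. Suppose that equality holds. Then every basis in
$P$ generates $\La$, and $P$ is standard by Theorem \ref{equality}. Write its
members as $t_ie_i$ and $t_{ij}(e_i-e_j)$, for a basis $(e_i)$ of $E$ and non-zero
real numbers $t_i,t_{ij}$. The $t_ie_i$ form a $\Z$-basis of $\La$. If we replace
$t_ie_i$ (resp.~$t_je_j$) by $t_{ij}(e_i-e_j)$, we obtain a basis in $P$ of index
$|t_{ij}/t_i|$ (resp.~$|t_{ij}/t_j|$). Hence all the $|t_i|$ and $|t_{ij}|$ have the
same value $t$, and $(te_i)$ is the required basis.

Conversely, for such a basis the matrix $M(P)$ has diagonal entries $n$ and
off-diagonal entries $-1$. Its determinant is $(n+1)^{n-1}$.
\end{proof}

\subsection{Proof of Coxeter's conjecture}

The next inequality does not require the vectors to be minimal.

\begin{prop}\label{mean}
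Let $P$ be a perfect frame in $E$ whose members lie in $\La$, and let $\mu$ be the
arithmetic mean of their norms. Then
\[
\det\La\le(n+1)\Big(\frac\mu2\Big)^n .
\]
If equality holds, then $\La$ is similar to $\A_n$.
\end{prop}

\begin{proof}
The frame has $n(n+1)/2$ members, so $\frac1n\sum_{v\in P}N(v)=(n+1)\mu/2$. By
Proposition \ref{detM} and Lemma \ref{bary}(2),
\[
(n+1)^{n-1}\det\La\ \le\ \det M(P)\cdot\det\La\ \le\
(n+1)^n\Big(\frac\mu2\Big)^n .
\]
This is the stated inequality. If both steps are equalities, then in the basis of
Proposition \ref{detM} the Gram matrix of $\La$ is proportional to the inverse of
$(n+1)I-J$. Since $J^2=nJ$, we have $\big((n+1)I-J\big)(I+J)=(n+1)I$. The Gram
matrix is therefore proportional to $I+J$, which is that of $\A_n$.
\end{proof}

We can now prove Conjecture \ref{conj}, together with uniqueness.

\begin{thm}\label{coxeter}
Every perfect lattice $\La$ of dimension $n\ge1$ satisfies
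\[
\gamma(\La)\ge\frac2{(n+1)^{1/n}}\,,
\]
with equality if and only if $\La$ is similar to $\A_n$.
\end{thm}

\begin{proof}
Choose a perfect frame in $S(\La)$ and apply Proposition \ref{mean}, where now
$\mu=\min\La$. The lattice $\A_n$ gives equality by Example \ref{An}.
\end{proof}

Since extreme lattices are perfect and $\A_n$ is extreme, we obtain the following.

\begin{cor}
In every dimension $n$, the smallest local maximum of the density of lattice sphere
packings is attained at $\A_n$, and up to similarity at no other extreme lattice.
\end{cor}

Proposition \ref{mean} also gives information on arbitrary lattices.

\begin{cor}
For every lattice $\La$ of dimension $n$, there is a non-zero quadratic form which
vanishes at all $v\in\La$ with
\[
N(v)<2\Big(\frac{\det\La}{n+1}\Big)^{1/n}.
\]
The sign $<$ may be replaced by $\le$ if and only if $\La$ is not similar to
$\A_n$.
\end{cor}

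\begin{proof}
If no such form existed, these vectors would contain a perfect frame, contradicting
Proposition \ref{mean}. With the sign $\le$, such a frame would give equality in
that proposition. For $\A_n$ the right-hand side is the minimum, and the minimal
vectors do contain a perfect frame.
\end{proof}

\section{Application to the Voronoi cells}\label{sec5}

\subsection{Barycenter matrices}

Let $\La^*$ be the dual lattice of $\La$. The barycenter matrix $M(S(\La))$ is the
Gram matrix, in the dual basis, of the integral quadratic form
\[
\beta(y)=\sum_{v\in S(\La)}(v\cdot y)^2,\qquad y\in\La^* .
\]
All the sections of this form can be bounded from below.

\begin{prop}
Let $\La$ be a perfect lattice of dimension $n$ and let $1\le j\le n$. The
restriction of $\beta$ to any sublattice of $\La^*$ of rank $j$ has determinant at
least
\[
(n+1-j)(n+1)^{j-1}.
\]
For every $j$ this bound is attained by $\A_n$. The barycenter matrix of $\La$ has
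determinant $(n+1)^{n-1}$ only if $\La$ is similar to $\A_n$.
\end{prop}

\begin{proof}
Let $y_1,\dots,y_j$ be a basis of the sublattice, let $F$ be its orthogonal
complement in $E$, and let $P\subset S(\La)$ be a perfect frame. The Gram matrix of
$\beta$ in this basis is $ZZ^t$, where $Z=(y_i\cdot v)$ is an integral matrix with
columns indexed by $S(\La)$. The non-zero $j\times j$ minors of $Z$ correspond to
the bases in $S(\La)/F$. Hence $\det ZZ^t\ge b(P/F)$ by the Cauchy--Binet formula,
and the bound follows from Corollary \ref{relative} with $k=n-j$. For $\A_n$ it is
attained by the principal $j\times j$ minors of $(n+1)I-J$.

Finally, $\det M(S(\La))\ge\det M(P)$ by Lemma \ref{bary}(1). If the first
determinant is $(n+1)^{n-1}$, then Proposition \ref{detM} provides a $\Z$-basis of
$\La$ for which all the $e_i$ and $e_i-e_j$ are minimal. Its Gram matrix is
proportional to $I+J$.
\end{proof}

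For $j=1$ the proof recovers the classical bound on the number of minimal vectors
outside a hyperplane.

\subsection{Well-rounded faces of lowest dimension}

\begin{prop}
Let $\La$ be a perfect lattice of dimension $n$ whose Voronoi cell is a simplex.
This cell has at least $(n+1)^{n-1}$ well-rounded faces of dimension $n-1$.
Equality holds if and only if the set of minimal vectors of $\La$ is similar to
that of $\A_n$.
\end{prop}

\begin{proof}
Here $S(\La)$ is itself a perfect frame, and the faces in question correspond to
the bases in it. By Theorems \ref{count} and \ref{equality} the bound holds, with
equality if and only if $S(\La)$ is standard. This is the case for the minimal
vectors of $\A_n$.

Conversely, let $S(\La)$ consist of vectors $t_ie_i$ and $t_{ij}(e_i-e_j)$. Two
distinct minimal vectors make an angle of at least $\pi/3$, so three coplanar pairs
of minimal vectors form a regular hexagon. Thus
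$t_{ij}(e_i-e_j)=\pm t_ie_i\pm t_je_j$, and all the coefficients have the same
absolute value $t$. The vectors $te_i$ and $te_i-te_j$ are then minimal, so the
Gram matrix of $(te_i)$ is proportional to $I+J$.
\end{proof}

\section{Application to Hermitian forms}\label{sec6}

Let $K\subset\CC$ be an imaginary quadratic field with ring of integers $\cO$. Let
$h(v)=v^*Av$ be a positive definite Hermitian form on $\CC^n$, and let $m$ be its
minimum on $\cO^n\smallsetminus\{0\}$. We put $\gamma(h)=m/(\det A)^{1/n}$. The
form is \emph{perfect} if no non-zero Hermitian form vanishes at all $v\in\cO^n$
with $h(v)=m$. These are the perfect forms which define the Voronoi complex of
$\mathit{GL}_n(\cO)$, see \cite{DGG}.

\begin{thm}\label{hermitian}
For every imaginary quadratic field and every $n\ge2$, a perfect Hermitian form
satisfies
\[
\det A\le\frac{n^{n-1}}{3(2n+1)^{n-2}}\,m^n,
\qquad\text{and hence}\qquad
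\gamma(h)\ge2\Big(\frac3{4n}\Big)^{1/n}.
\]
\end{thm}

\begin{proof}
In this proof, dimensions, spans and bases are taken over $\CC$. The identities
\eqref{eq:marked} and \eqref{eq:sort} remain valid. For a complex vector space $V$
of dimension $n\ge0$, let $\cH(V)$ be the span of the functions $\varphi\bar\psi$
with $\varphi,\psi\in V^*$. It is the complexification of the real space of
Hermitian forms, and it has dimension $n^2$. Call $P$ a \emph{Hermitian frame} if
$\cH(V)\to\CC^P$ is bijective, and define the level as in Definition \ref{level},
with Hermitian frames in place of perfect frames.

Let $F$ be a subspace of dimension $k$. With $W$ and $y_i$ as in the proof of
Lemma \ref{quotient}, we have
\[
\cH(V)=\cH(V/F)\oplus\bigoplus_{i=1}^k\bar y_iW\oplus
\bigoplus_{i=1}^ky_i\overline W\oplus\lan y_i\bar y_j: 1\le i,j\le k\ran .
\]
Apply Lemma \ref{laplace}. As in Lemma \ref{quotient}, the first summand gives a
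Hermitian frame in $V/F$, and each of the $2k$ middle summands gives a basis of
$V/F$. So passing to the quotient by $F$ raises the level by $2k$.

We claim that a family of level $x$ contains at least
\[
c'(n,x)=(x+1)(2n+x+1)^{n-1}
\]
bases, and we argue by the same double induction as in Theorem \ref{count}. The
case $n=0$ is trivial. For $n\ge1$ and $x=0$, identity \eqref{eq:marked} gives
\begin{equation}\label{eq:herm}
b(P)\ge n\,c'(n-1,2)=3n(2n+1)^{n-2}.
\end{equation}
This is at least $c'(n,0)$, since $3n\ge2n+1$. For $x\ge1$ put $t=2n+x$. Identity
\eqref{eq:sort} bounds the number of bases from below by
\begin{align*}
\sum_{k=0}^n\binom nk c'(n-k,\,x-1+2k)
&=\sum_{k=0}^n\binom nk(x+2k)\,t^{n-k-1}\\
&=\frac{x(t+1)^n+2n(t+1)^{n-1}}t=c'(n,x).
\end{align*}
This proves the claim, and with it \eqref{eq:herm}.

Now choose a Hermitian frame $P$ among the minimal vectors of $h$, and put
$M=\sum_{v\in P}vv^*$. A non-zero element of $\cO$ has absolute value at least $1$,
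so $\det M\ge b(P)$ by the Cauchy--Binet formula. The matrix $AM$ has positive
eigenvalues and trace $n^2m$, whence $\det A\cdot\det M\le(nm)^n$. Together with
\eqref{eq:herm}, this gives the first inequality. The second follows from
$(2n+1)^{n-2}\ge(2n)^{n-2}$.
\end{proof}

\begin{cor}
For $K=\Q(\sqrt{-1})$ and $K=\Q(\sqrt{-3})$, the smallest value of $\gamma$ on
perfect Hermitian forms in $n$ variables tends to $2$ as $n\to\infty$.
\end{cor}

\begin{proof}
By Theorem \ref{hermitian}, it is enough to exhibit a perfect form with
$\gamma\le2$ for each $n\ge3$. Let $\zeta$ be a primitive fourth (resp.~third) root
of unity. We restrict the standard Hermitian form to the complex root lattice
\[
L=\{z\in\cO^n : z_1+\dots+z_n\equiv0 \bmod(1-\zeta)\}.
\]
This is a free $\cO$-module of determinant $|1-\zeta|^2\ge1$. It has no vector of
norm $1$, and it contains the vectors $\varepsilon_j-\zeta^r\varepsilon_k$ for
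$j\ne k$ and $r\in\Z$, where $(\varepsilon_j)$ is the standard basis. Hence its
minimum is $2$, and $\gamma\le2$.

Suppose that a Hermitian form with matrix $H$ vanishes at these vectors. Then
$H_{jj}+H_{kk}=2\operatorname{Re}(\zeta^rH_{jk})$ for all $r$. Averaging over $r$
gives $H_{jj}+H_{kk}=0$, and then $H_{jk}=0$ because $\zeta$ is not real. As
$n\ge3$, the diagonal entries vanish as well. The form is therefore perfect.
\end{proof}

\end{document}
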